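\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\md}{\mathrm d}
\newcommand{\mD}{\mathrm D}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Var}{Var}

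\begin{document}

\title[Fluctuations of curved interfaces]{Gaussian fluctuations of gradient interfaces around curved profiles, in and out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ginzburg--Landau $\nabla\phi$ interface model on a bounded domain in any dimension, with initial and boundary data that are curved on the macroscopic scale. We prove that the fluctuations of the Langevin dynamics converge to the solution of the stochastic heat equation obtained by linearising the hydrodynamic equation. We also prove that the fluctuations of the Gibbs measure converge to the inhomogeneous Gaussian free field determined by the limit shape. The potential is convex, but its second derivative may be unbounded and may vanish, as for $V(s)=s^4$. Both theorems follow from a homogenisation result for a random walk among time-dependent degenerate conductances that are not stationary.
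\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Random walks among time-dependent conductances are a basic tool for the $\nabla\phi$ interface model. By the Helffer--Sj\"ostrand representation \cite{HS94}, the response of the interface to a small perturbation is the transition kernel of a walk among the conductances $V''(\nabla\phi)$, where $V$ is the interaction potential. For a flat interface in equilibrium these conductances are stationary and ergodic. Homogenising them gives the Gaussian free field limit of Naddaf and Spencer \cite{NS97} and the dynamic version of Giacomin, Olla and Spohn \cite{GOS01}. Andres, Chiarini, Deuschel and Slowik \cite{ACDS18} proved an invariance principle for stationary ergodic conductances that are not uniformly elliptic, and Andres and Taylor \cite{AT21} used this theory to treat potentials with unbounded $V''$.

An interface that is curved, or that moves, produces conductances which are not stationary. Its law of large numbers goes back to Funaki and Spohn \cite{FS97}. The corresponding central limit theorem should be governed by the linearisation of the macroscopic equation around the macroscopic profile. In this paper we prove this in every dimension, both for the dynamics out of equilibrium and for the Gibbs measure with curved boundary data. To our knowledge both statements are new for $d\ge2$ even when $V$ is uniformly convex. We allow conductances that are unbounded and have no negative first moment.

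\subsection{The setting}
Let $d\ge1$, let $U\subset\R^d$ be a bounded Lipschitz domain and let $h_0:\R^d\to\R$ be Lipschitz. Set $\La_N=NU\cap\Z^d$ and $\ell_N(x)=Nh_0(x/N)$, and let $E_N$ be the set of nearest-neighbour edges with an endpoint in $\La_N$. For $e=\{x,x+e_i\}$ we write $\nabla\phi(e)=\phi(x+e_i)-\phi(x)$. A function $j$ on edges is also regarded as the vector field $j_i(x)=j(\{x,x+e_i\})$, and $\nabla\cdot j(x)=\sum_i(j_i(x)-j_i(x-e_i))$. Products and functions of edge fields are taken edge by edge.

A configuration is a function $\phi:\Z^d\to\R$ which equals $\ell_N$ outside $\La_N$. Its energy is $H_N(\phi)=\sum_{e\in E_N}V(\nabla\phi(e))$, and the Gibbs measure $\mu_N$ has density proportional to $e^{-H_N}$. It is reversible for the Langevin dynamics
\begin{equation}\label{eq:sde}
 \md\phi_r(x)=\nabla\cdot V'(\nabla\phi_r)(x)\,\md r+\sqrt2\,\md B_r(x),\qquad x\in\La_N .
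\end{equation}

\begin{assumption}\label{ass:V}
The potential $V\in C^2(\R)$ is even and convex, and
\begin{enumerate}[(i)]
\item $V''(s)+1/V''(s)=o(sV'(s))$ as $|s|\to\infty$;
\item the zero set $Z$ of $V''$ is finite, and $V''(s)\ge c\,\mathrm{dist}(s,Z)^2$ near $Z$ for some $c>0$.
\end{enumerate}
\end{assumption}

\begin{remark}
We call $V$ \emph{uniformly convex} if $0<\inf V''\le\sup V''<\infty$. Besides such potentials, the assumption admits $|s|^\alpha$ for $2\le\alpha\le4$, $(1+s^2)^{\alpha/2}$ for all $\alpha>1$, $s^2+s^{2k}$ and $\cosh s$. It implies that $V$ is strictly convex. It also gives $V'V''\ge1/s$ for large $s$, so that $V'(s)\to\infty$ and
\begin{equation}\label{eq:growth}
 |s|+|V'(s)|+V''(s)=o(sV'(s))\qquad\text{as }|s|\to\infty.
\end{equation}
\end{remark}

We identify a function on $\Z^d$ with the function on $\R^d$ that is constant on the cells $C_x=N^{-1}(x+[0,1)^d)$. Functions on $U$ are extended by zero, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\R^d)$. Let $\Pi_N$ be the orthogonal projection onto the span of the indicators of $C_x$, $x\in\La_N$. All the systems are driven by one space-time white noise $W$, through $B_{N^2t}(x)=N^{1+d/2}W([0,t]\times C_x)$, and $\phi_0$ is independent of $W$. The rescaled interface and its \emph{fluctuation field} are
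\[
 h^N_t=N^{-1}\phi_{N^2t},\qquad Y^N_t=N^{d/2}\big(h^N_t-\E h^N_t\big).
\]

For $p\in\R^d$ let $Z_N(p)$ be the normalising constant of $\mu_N$ when $U=(0,1)^d$ and $h_0(y)=p\cdot y$. The \emph{surface tension} is
\begin{equation}\label{eq:sigma}
 \sigma(p)=\lim_{N\to\infty}\sigma_N(p),\qquad\sigma_N(p)=-N^{-d}\log\big(Z_N(p)/Z_N(0)\big).
\end{equation}
Proposition~\ref{prop:sigma} shows that the limit exists and is of class $C^2$ with positive definite Hessian. The hydrodynamic equation is
\begin{equation}\label{eq:hydro}
 \partial_th=\nabla\cdot\mD\sigma(\nabla h)\quad\text{in }(0,T)\times U,\qquad h_t=h_0\quad\text{outside }U.
\end{equation}

\begin{assumption}\label{ass:h}
One of the following holds.
\begin{enumerate}[(a)]
\item \emph{Non-equilibrium.} We have $\E\sum_x(\phi_0(x)-\ell_N(x))^2=o(N^{d+2})$, and $h$ is a weak solution of \eqref{eq:hydro} with initial value $h_0$ and $h-h_0\in C([0,T];L^2(U))\cap L^2(0,T;H^1_0(U))$.
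\item \emph{Equilibrium.} The law of $\phi_0$ is $\mu_N$, and $h_t\equiv h_*$ is a time-independent weak solution of \eqref{eq:hydro} with $h_*-h_0\in H^1_0(U)$.
\end{enumerate}
Unless $V$ is uniformly convex, we assume in addition that $\nabla h$ is bounded.
\end{assumption}

\begin{remark}
If $V$ is uniformly convex, then so is $\sigma$, and $h$ exists for all $U$, $h_0$ and $T$. For general $V$, a solution with bounded gradient exists for all times when $U$ is convex and $h_0|_{\partial U}$ satisfies the bounded slope condition; see \cite{BDMS17} for (a) and \cite{HS66} for (b). This covers every Lipschitz $h_0$ that is affine on $\partial U$. It also covers every $h_0\in C^2$ if $U$ is smooth and uniformly convex.
\end{remark}

Under these assumptions the linearised operator
\[
 \cL_s=\nabla\cdot\mD^2\sigma(\nabla h_s)\nabla,
\]
with Dirichlet conditions on $\partial U$, is uniformly elliptic with bounded measurable coefficients. For $f\in L^2(U)$ we denote by $S_{s,t}f$, $s\le t$, the solution of $\partial_su+\cL_su=0$ with $u_t=f$.

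\subsection{Main results}
The first theorem concerns the dynamics. For random initial data we require the Poincar\'e inequality
\begin{equation}\label{eq:PI}
 \Var F(\phi_0)\le CN^2\,\E\sum_{x\in\La_N}(\partial_xF(\phi_0))^2
\end{equation}
for Lipschitz $F\in C^1$, with $C$ independent of $N$. It holds trivially if $\phi_0$ is deterministic.

\begin{theorem}\label{thm:dyn}
Suppose that Assumptions~\ref{ass:V} and~\ref{ass:h}(a) and \eqref{eq:PI} hold. Then for all $t\in[0,T]$ we have $h^N_t\to h_t$ in $L^2(\PP;L^2(U))$, and for every $f\in L^2(U)$,
\begin{equation}\label{eq:main}
 \langle Y^N_t,f\rangle-\langle Y^N_0,S_{0,t}f\rangle-\sqrt2\int_0^t\!\!\int_US_{s,t}f(y)\,W(\md s,\md y)\;\longrightarrow\;0\quad\text{in }L^2(\PP).
\end{equation}
In particular, if $\phi_0$ is deterministic, then $\one_UY^N_t\to Y_t$ in $L^2(\PP;H^{-\alpha}(\R^d))$ for every $\alpha>d/2$, where $Y$ is the mild solution of
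\[
 \partial_tY=\nabla\cdot\big(\mD^2\sigma(\nabla h)\nabla Y\big)+\sqrt2\,\dot W,\qquad Y_0=0,\qquad Y|_{\partial U}=0 .
\]
\end{theorem}

The second theorem describes the Gibbs measure near its limit shape.

\begin{theorem}\label{thm:stat}
Suppose that Assumptions~\ref{ass:V} and~\ref{ass:h}(b) hold, and let $\cL=\nabla\cdot\mD^2\sigma(\nabla h_*)\nabla$. Then $\E h^N_0\to h_*$ in $L^1(U)$, and for every $\alpha>d/2$ the field $\one_UY^N_0$ converges in law in $H^{-\alpha}(\R^d)$ to the centred Gaussian field with covariance $(-\cL)^{-1}$. Moreover, $\Var\langle Y^N_0,f\rangle\to\langle f,(-\cL)^{-1}f\rangle$ for all $f\in L^\infty(U)$.
\end{theorem}

Both are consequences of a statement about a random walk. Given the path of $\phi$, let $X$ jump across $e$ at rate $\om_r(e)=V''(\nabla\phi_r(e))$, and kill it when it leaves $\La_N$. Its rescaled transition operators are
\[
 S^N_{s,t}f(x)=\mathrm E^\om_{N^2s,x}\big[\Pi_Nf(X_{N^2t})\big].
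\]

\begin{theorem}\label{thm:hom}
Suppose that Assumptions~\ref{ass:V} and~\ref{ass:h} hold. Then, for all $0\le s\le t\le T$ and $f\in L^2(U)$,
\[
 \lim_{N\to\infty}\E\big\|S^N_{s,t}f-S_{s,t}f\big\|^2=0.
\]
\end{theorem}

The invariance principle in \cite{ACDS18} holds almost surely and from a fixed starting point, whereas Theorem~\ref{thm:hom} is a mean square statement. On the other hand, our conductances are neither stationary nor ergodic, and their local law is not given in advance. For $V(s)=s^4$ they also violate the basic hypothesis $\E[1/\om]<\infty$ of \cite{ACDS18}.

For uniformly convex potentials, the hydrodynamic limit is due to Funaki and Spohn \cite{FS97} on the torus and to Nishikawa \cite{Ni03} on domains; see \cite{Fu05} for a survey. Armstrong and Dario \cite{AD24} made it quantitative, and Dario \cite{Da24} proved it for a class of degenerate potentials. The $C^2$ regularity of $\sigma$ in the uniformly convex case was established in \cite{AW22,AD24}. The central limit theorems that we know of for $d\ge2$ concern macroscopically flat interfaces in equilibrium. Besides \cite{NS97,GOS01,AT21}, they include Miller's theorem for planar domains with nearly affine boundary data \cite{Mi11}, and the recent results for classes of non-convex potentials \cite{BCS26} and for Lipschitz surfaces on the triangular lattice \cite{OA26}. Theorem~\ref{thm:stat} is the analogue, for real-valued heights, of the prediction of Kenyon and Okounkov \cite{KO07} for dimers.

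Out of equilibrium, the closest result is that of Chang and Yau \cite{CY92} on the one-dimensional conservative Ginzburg--Landau model, which is the dynamics of $\nabla\phi$ when $d=1$. For exclusion processes, relative entropy estimates give non-equilibrium fluctuations in dimensions $d\le3$ \cite{JM18,LS26}.

\begin{remark}
We centre $Y^N$ at the mean. For $d\ge2$ the difference $\E h^N-h$ is in general not $o(N^{-d/2})$, even for quadratic $V$. We obtain no rate of convergence. Tightness in path space is proved only for bounded $V''$ (Remark~\ref{rem:tight}). Potentials with flat pieces, hard constraints or zeros of $V''$ of order greater than two are not covered.
\end{remark}

\subsection{The method}
The derivative of $\langle Y^N_t,f\rangle$ with respect to the noise is $\sqrt2\,S^N_{s,t}f$. By the Gaussian Poincar\'e inequality, the variance of the left-hand side of \eqref{eq:main} is therefore controlled by $\E\|S^N_{s,t}f-S_{s,t}f\|^2$. So the central limit theorem reduces to a law of large numbers for the linearised dynamics, for which no rate is needed. This is why the dimension plays no role. A related use of Poincar\'e inequalities appears in \cite{DGO20}.

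To prove Theorem~\ref{thm:hom} we look at the system from a random point of space-time and pass to a stationary limit. A single energy identity for stationary fields (Lemma~\ref{lem:id}) gives the uniqueness of the limiting environment, local equilibrium and the homogenised coefficients. Its proof uses a truncation, as in \cite{BM92}, and needs first moments only. The coupling through a common noise is taken from \cite{FS97}. The principle that homogenisation commutes with linearisation was developed for uniformly elliptic problems in \cite{AFK21,AD24}.

Local equilibrium alone is not enough when the weights degenerate. A surface of poorly conducting edges has vanishing density and is invisible in the local limit, but it can block the walk. We exclude such surfaces by showing that suitable resistances are uniformly integrable. Following Mourrat and Otto \cite{MO16}, Biskup and Rodriguez \cite{BR18} and Dario \cite{Da24}, we average the conductances over time before inverting them. An average can be small only if a large drift holds the gradient near a zero of $V''$, and we control the drift through the Fisher information of the non-equilibrium law.

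Section~\ref{sec:stat} studies the stationary limits. Section~\ref{sec:hom} proves local equilibrium and Theorem~\ref{thm:hom}, and Section~\ref{sec:clt} deduces Theorems~\ref{thm:dyn} and~\ref{thm:stat}. The uniform integrability estimates are proved in Section~\ref{sec:ui}.

Assumption~\ref{ass:V} is in force throughout. The constants $c,C\in(0,\infty)$ do not depend on $N$ and may vary from line to line. Microscopic times are called $r$ and macroscopic times $s,t$.

\section{Stationary environments and the surface tension}\label{sec:stat}

\subsection{Setup and preliminaries}
In this section and in Section~\ref{sec:ui}, $\ell_N$ may be any sequence with $\sup_{N,e}|\nabla\ell_N(e)|<\infty$. We write
\[
 \psi=\phi-\ell_N,\qquad g=\nabla\phi,\qquad J=V'(g),\qquad\om=V''(g).
\]
We assume that either $\E\sum_x\psi_0(x)^2=o(N^{d+2})$, or $\phi_0$ has law $\mu_N$ (the \emph{stationary case}). For a bounded interval $I$ and a random edge field $F=F^N$, set
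\[
 [F]_I=N^{-d-2}\,\E\int_{N^2I}\sum_{e\in E_N}F_r(e)\,\md r.
\]
We call $F$ \emph{uniformly integrable} (UI) on $I$ if $\lim_{K\to\infty}\limsup_N[\,|F|\one_{|F|>K}]_I=0$. Write $e'\sim e$ if $e'\in E_N$ meets $e$, including $e'=e$. For integers $n\ge0$ and $r\in[n,n+1)$ define the \emph{resistance}
\[
 \varrho_r(e)=\Big(\int_n^{n+1}\om_{r'}(e)\,\md r'\Big)^{-1}+\sum_{e'\sim e}\int_n^{n+1}\om_{r'}(e')\,\md r'.
\]

\begin{prop}\label{prop:ui}
Let $0<\ve<T/2$.
\begin{enumerate}[(i)]
\item We have
\begin{equation}\label{eq:energy}
 \tfrac12\E\|N^{-1}\psi_{N^2T}\|^2+[J\nabla\psi]_{(0,T)}\le T|U|+o(1),
\end{equation}
where the first term is omitted in the stationary case. Moreover, $[gJ]_{(0,T)}$ is bounded, and $g$, $J$, $\om$ are UI on $(0,T)$. If $\psi_0=0$, and in the stationary case, the bound depends on $\ell_N$ only through $\sup|\nabla\ell_N|$.
\item The field $\varrho$ is UI on $(\ve,T)$. In the stationary case it is UI on $(0,T)$.
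\item Let $G=\nabla v$, where $v$ is constant in time outside $\La_N$ and solves $\partial_rv=\pm\nabla\cdot(\om\nabla v)$ in $[0,N^2T]\times\La_N$, with a fixed sign. Then for $r\in[n,n+1)\subset[0,N^2T]$,
\begin{equation}\label{eq:moder}
 G_r(e)^2\le C\varrho_r(e)\sum_{e'\sim e}\int_n^{n+1}\om_{r'}(e')\,G_{r'}(e')^2\,\md r'.
\end{equation}
If $[\om G^2]_{(0,T)}$ is bounded, then $\om G$ is UI on $(0,T)$ and $G$ is UI on $(\ve,T-\ve)$.
\end{enumerate}
\end{prop}

The proof is given in Section~\ref{sec:ui}. We now describe the limiting objects. They are random fields on $\R\times\Z^d$, continuous in time. Stationarity and ergodicity refer to space-time shifts, which act on $B$ through its increments. Inside expectations, a field without arguments is evaluated at the origin.

\begin{definition}
A \emph{stationary solution} is a stationary law $\bP$ of a pair $(g,B)$ with the following properties, where $J=V'(g)$:
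\begin{enumerate}[(i)]
\item each $g_r$ is a gradient, $\md g=\nabla(\nabla\cdot J\,\md r+\sqrt2\,\md B)$ and $\bE[g\cdot J]<\infty$;
\item the increments of $B$ after time $r$ are those of independent Brownian motions, independent of the $\sigma$-field $\mathcal F_r$ generated by $g$ and the increments of $B$ up to time $r$.
\end{enumerate}
Its \emph{tilt} is $\bE g$ and its \emph{stress} is $\bE J$. A \emph{tangent field} over $\bP$ is a gradient field $G$, jointly stationary with $g$, such that $\partial_rG=\pm\nabla\nabla\cdot(\om G)$ and $\bE[|G|+G\cdot\om G]<\infty$. It is called \emph{forward} or \emph{backward} according to the sign.
\end{definition}

Let $Q=I\times U$ with $I\subset(0,T)$. Choose $z=(t,y)$ uniformly in $Q$, independently of everything else, and shift the fields $g$ and $B$ so that $(N^2t,\lfloor Ny\rfloor)$ becomes the origin. If $\bar I\subset(0,T)$, we may include a field $G$ as in Proposition~\ref{prop:ui}(iii) with $[\om G^2]_{(0,T)}$ bounded. Any fixed window lies in the domain of definition with probability tending to one, so it does not matter how the fields are extended.

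\begin{lemma}[local limits]\label{lem:loc}
Every subsequence has a further subsequence along which the joint law of $z$ and the shifted fields converges weakly to a law $|Q|^{-1}\md z\,\bP_z$. For a.e.\ $z$, the pair $(g,B)$ is a stationary solution under $\bP_z$, and $G$ is a tangent field. Moreover,
\begin{align}
 \E F_{N^2t}(\lfloor Ny\rfloor)&\rightharpoonup\bE_zF\ \text{ in }L^1(Q)&&\text{for }F\in\{g,J,G,\om G\},\label{eq:weak}\\
 \int_Q\bE_z\sum_iF_i\,\md z&\le\liminf_N\,[F]_I&&\text{for }F\in\{gJ,\om G^2\}.\label{eq:fatou}
\end{align}
Apart from the law of $B$, all this remains true if $\PP$ is conditioned on events whose probabilities are bounded away from zero.
\end{lemma}

\begin{proof}
The values of $g$ and $G$ at the origin are bounded in $L^1$. Their time increments are integrals of UI fields, plus Brownian increments in the case of $g$. This gives tightness for locally uniform convergence. A fixed microscopic shift moves $z$ by $o(1)$, so a.e.\ $\bP_z$ is stationary. The integrated equations, the gradient property and the independence in (ii) pass to the limit. Finally, \eqref{eq:weak} follows from uniform integrability and \eqref{eq:fatou} from Fatou's lemma. Conditioning changes the bounds used here by a constant factor only.
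\end{proof}

\subsection{Construction of the stationary solutions}
The main statement of this section is the following.

\begin{prop}\label{prop:sigma}
For each $p\in\R^d$ there is exactly one ergodic stationary solution $\bP^p$ with tilt $p$. The limit \eqref{eq:sigma} exists and is of class $C^2$, the stress of $\bP^p$ is $\tau(p):=\mD\sigma(p)$, and $A(p):=\mD^2\sigma(p)$ is positive definite. Every forward or backward tangent field over $\bP^p$ satisfies
\begin{equation}\label{eq:tangent}
 \bE[\om G]=A(p)\,\bE G,\qquad\bE[G\cdot\om G]\ge\bE G\cdot A(p)\,\bE G.
\end{equation}
Finally, $\inf V''\le A(p)\le\sup V''$.
\end{prop}

We prepare the proof with two lemmas.

\begin{lemma}[energy identity]\label{lem:id}
Let $\kappa\in\{0,1\}$. Let $g$ and $j$ be jointly stationary and ergodic edge fields such that $g$ is a gradient, $\md g=\nabla(\nabla\cdot j\,\md r+\sqrt{2\kappa}\,\md B)$, and $g_i$, $j_i$, $g_ij_i$ are integrable. If $\kappa=1$, suppose that $g$ and $j$ are adapted to a filtration in which the $B(x)$ are independent Brownian motions. Then
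\[
 \bE[g\cdot j]=\bE g\cdot\bE j+\kappa .
\]
\end{lemma}

\begin{proof}
Put $\bar g=\bE g$ and $\bar j=\bE j$. Define $\chi_r$, $r\ge0$, by $\chi_0(0)=0$, $\nabla\chi_0=g_0-\bar g$ and $\md\chi=\nabla\cdot j\,\md r+\sqrt{2\kappa}\,\md B$. Then $\nabla\chi_r=g_r-\bar g$. Fix a non-negative, non-zero $\theta\in C_c^\infty(\R^d)$. Let $\theta_L$ be the probability measure on $\Z^d$ proportional to $\theta(\cdot/L)$, and set $c_r=\sum_x\theta_L(x)\chi_r(x)$.

\textsc{Step 1.} We show that $\chi$ is sublinear on average. By the mean ergodic theorem, the spatial averages of $g_r$ converge in $L^1$. The limit does not depend on $r$, because $g_r-g_0$ is the gradient of an integrable, spatially stationary field. The limit is therefore invariant under all shifts, and equals $\bar g$.

For $\delta>0$ let $\chi^\delta=\theta_{\delta L}*\chi_0$. Summing gradients along paths gives $\bE|\chi_0(x)-\chi^\delta(x)|\le C\delta L$. For $|x-x'|\le CL$ it also gives
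\[
 \bE|\chi^\delta(x)-\chi^\delta(x')|\le CL\,\bE|\theta_{\delta L}*(g_0-\bar g)|=o(L).
\]
Since $\delta$ is arbitrary, $\bE|\chi_r(x)-c_r|=o(L)$ uniformly in $|x|\le CL$, first for $r=0$ and then for all $r$ by stationarity. Further,
\[
 c_{tL^2}-c_0=-\int_0^{tL^2}\sum_x\nabla\theta_L\cdot(j_r-\bar j)\,\md r+\sqrt{2\kappa}\sum_x\theta_L(x)B_{tL^2}(x).
\]
The first term is $o(L)$ in $L^1$ by the mean ergodic theorem, and the second is $O(L^{1-d/2})$ in $L^2$. Hence $\chi^L_t:=(\chi_{tL^2}-c_0)/L$ satisfies
\begin{equation}\label{eq:sublin}
 \sup_{|x|\le CL}\bE|\chi^L_t(x)|\to0\qquad\text{for each }t\in[0,1].
\end{equation}

\textsc{Step 2.} Let $\Theta(s)=\sqrt{1+s^2}-1$. It\^o's formula and a summation by parts give
\[
 \bE\sum_x\theta_L\big(\Theta(\chi^L_1)-\Theta(\chi^L_0)\big)=\bE\int_0^1\sum_x\Big(\kappa\,\theta_L\Theta''(\chi^L_t)-j_{tL^2}\cdot L\nabla\big(\theta_L\Theta'(\chi^L_t)\big)\Big)\md t.
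\]
The martingale has mean zero since $\Theta'$ is bounded. The left-hand side tends to zero by \eqref{eq:sublin}. On the right,
\[
 L\nabla_i\big(\theta_L\Theta'(\chi^L)\big)=\theta_L\,\vartheta_i\,(g_i-\bar g_i)+L(\nabla_i\theta_L)\,\Theta'(\chi^L(\cdot+e_i)),
\]
where $\vartheta_i\in[0,1]$ is a difference quotient of $\Theta'$. By \eqref{eq:sublin}, the bounded quantities $\vartheta_i$, $\Theta''(\chi^L)$ and $\Theta'(\chi^L)$ tend in probability to $1$, $1$ and $0$. The variables $j_i$ and $j_i(g_i-\bar g_i)$ are integrable and identically distributed, and $|L\nabla\theta_L|\le CL^{-d}$. So the right-hand side tends to $\kappa-\bE[j\cdot(g-\bar g)]$.
\end{proof}

\begin{lemma}\label{lem:mono}
\begin{enumerate}[(i)]
\item Almost every ergodic component of a stationary solution is a stationary solution.
\item An ergodic stationary solution with tilt $q$ and stress $\tau$ has $\bE[g\cdot J]=q\cdot\tau+1$.
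\item Two distinct ergodic stationary solutions, with tilts $q,q'$ and stresses $\tau,\tau'$, satisfy $(q-q')\cdot(\tau-\tau')>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The indicator of an invariant event is a limit of ergodic averages taken over the past. It is therefore $\mathcal F_r$-measurable for every $r$, up to null sets, and conditioning on the invariant $\sigma$-field does not affect the future increments of $B$.

(ii) This is Lemma~\ref{lem:id} with $\kappa=1$.

(iii) Couple the two solutions so that they share $B$ and are conditionally independent given $B$. This coupling is stationary. Pass to an ergodic component, which has the same two marginals. Write $\tilde g,\tilde J$ for the fields of the second solution. Then $\partial_r(g-\tilde g)=\nabla\nabla\cdot(J-\tilde J)$. Since $V$ is even and convex,
\[
 0\le(g_i-\tilde g_i)(J_i-\tilde J_i)\le4(g_iJ_i+\tilde g_i\tilde J_i).
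\]
Lemma~\ref{lem:id} with $\kappa=0$ gives $(q-q')\cdot(\tau-\tau')=\bE[(g-\tilde g)\cdot(J-\tilde J)]$. If this vanishes, then $g=\tilde g$ by strict convexity, and the solutions coincide.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sigma}]
Let $U=(0,1)^d$ and $\ell_N(x)=p_N\cdot x$ with $p_N\to p$. We regard $\xi\in\R^d$ as a constant edge field.

\textsc{Step 1.} Suppose that $\psi_0=0$, or that we are in the stationary case. Take a local limit on $(0,2)\times U$ and let $\bP$ be the average of $\bP_z$ over $z$. The sum of $\nabla\psi$ over the edges of each direction vanishes, so $\bE g=p$. By \eqref{eq:energy}, \eqref{eq:weak} and \eqref{eq:fatou}, we have $\bE[g\cdot J]\le p\cdot\bE J+1$. Let $(q,\tau)$ and $(q',\tau')$ be the tilts and stresses of two independently sampled ergodic components of $\bP$. By Lemma~\ref{lem:mono}(ii),
\[
 \tfrac12\,\bE\big[(q-q')\cdot(\tau-\tau')\big]=\bE[g\cdot J]-1-p\cdot\bE J\le0 .
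\]
By Lemma~\ref{lem:mono}(iii), the two components coincide almost surely. Thus $\bP$ is ergodic with tilt $p$, and $\bP_z=\bP$ for a.e.\ $z$. The same lemma gives uniqueness. Call this law $\bP^p$ and its stress $\tau(p)$.

In the stationary case the dynamics is reversible, so the law of $g$ under $\bP^p$ is invariant under time reversal. It is therefore enough to consider forward tangent fields. Also $\xi\cdot\mD\sigma_N(p_N)=[\xi J]_{(0,1)}$ in this case, so
\begin{equation}\label{eq:Dsigma}
 \mD\sigma_N(p_N)\to\tau(p).
\end{equation}

\textsc{Step 2.} Let $\mathcal S\subset\R^{2d}$ be the set of pairs $(\bE G,\bE[\om G])$ of ergodic forward tangent fields over $\bP^p$. Two such fields can be coupled over the same $g$, and after passing to an ergodic component we can take linear combinations. Hence $\mathcal S$ is a linear space. By ergodic decomposition, it also contains the pair of every forward tangent field. For an ergodic tangent field, Lemma~\ref{lem:id} gives
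\begin{equation}\label{eq:quad}
 \bE[G\cdot\om G]=\bE G\cdot\bE[\om G].
\end{equation}
If $\bE G=0$, this forces $\om G=0$. So $\mathcal S$ is the graph of a linear map $A(p)$, defined on a subspace of $\R^d$.

\textsc{Step 3.} Let $\psi_0=0$ and define $\tau_N(p_N)$ by $\xi\cdot\tau_N(p_N)=[\xi J]_{(1,2)}$. For a fixed realisation of the noise, $\phi$ is continuously differentiable in $p_N$. Its derivative $v$ in the direction $\xi$ solves $\partial_rv=\nabla\cdot(\om\nabla v)$, with initial and boundary values $\xi\cdot x$. Put $G=\nabla v$. Testing the equation with $v-\xi\cdot x$ gives
\[
 [\om G^2]_{(0,3)}\le[\om\xi^2]_{(0,3)}\le C|\xi|^2,
\]
locally uniformly in $p_N$. Define the matrix $A_N(p_N)$ by $\xi'\cdot A_N(p_N)\xi=[\xi'\om G]_{(1,2)}$. By Fubini's theorem,
\begin{equation}\label{eq:tauN}
 \tau_N(p+\xi)-\tau_N(p)=\int_0^1A_N(p+s\xi)\xi\,\md s.
\end{equation}

Now take a local limit of $(g,B,G)$ on $(1,2)\times U$ and average it over $z$. By Step~1 we obtain a tangent field over $\bP^p$, and its mean is $\xi$. So $A(p)$ is defined on all of $\R^d$, and \eqref{eq:weak} gives $A_N(p_N)\to A(p)$. This holds for every sequence $p_N\to p$. Hence $A$ is continuous and the convergence is locally uniform. Since $\tau_N\to\tau$ by Step~1, \eqref{eq:tauN} shows that $\tau\in C^1$ with $\mD\tau=A$. By \eqref{eq:Dsigma}, $\sigma_N$ converges and $\mD\sigma=\tau$.

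The first part of \eqref{eq:tangent} holds by the definition of $A$. The second follows from \eqref{eq:quad} and Jensen's inequality. Each $g_r(e)$ is a semimartingale with quadratic variation $4r$, so it spends no time in $Z$, and $\om>0$ almost surely. Thus \eqref{eq:quad} shows that $A(p)$ is positive definite. Together with the Cauchy--Schwarz inequality it also gives $\inf V''\le A(p)\le\sup V''$.
\end{proof}

\section{Local equilibrium and homogenisation}\label{sec:hom}
We return to $\ell_N=Nh_0(\cdot/N)$ and suppose that Assumption~\ref{ass:h} holds.

\begin{prop}\label{prop:loceq}
Every local limit on $Q=(0,T)\times U$ satisfies $\bP_z=\bP^{\nabla h(z)}$ for a.e.\ $z$. In case (a), $h^N_T\to h_T$ in $L^2(\PP;L^2(U))$. In case (b), $\E h^N_0\to h_*$ in $L^1(U)$.
\end{prop}

\begin{proof}
Set $w^N_t=N^{-1}\psi_{N^2t}$ and $w=h-h_0$. Let $q$ be the tilt of the ergodic component under $\bP_z$, and put $\bar J(z)=\bE_zJ=\bE_z\tau(q)$.

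Consider case (a). By Rademacher's theorem, $\nabla\ell_N(\lfloor Ny\rfloor)\to\nabla h_0(y)$ boundedly for a.e.\ $y$. Hence \eqref{eq:energy}, Lemma~\ref{lem:loc} and Lemma~\ref{lem:mono}(ii) give
\begin{equation}\label{eq:1}
 \tfrac12\limsup_N\E\|w^N_T\|^2+\int_Q\bE_z\big[\tau(q)\cdot(q-\nabla h_0)\big]\md z\le0 .
\end{equation}
The functions $\E w^N_t$ are bounded in $L^2$. They are weakly equicontinuous in $t$, since $J$ is UI. Along a subsequence they converge weakly, for every $t$, to a weakly continuous limit $\tilde w_t$, and by \eqref{eq:weak},
\[
 \tilde w_0=0,\qquad\partial_t\tilde w=\nabla\cdot\bar J\ \text{ in }Q,\qquad\nabla\tilde w=\bE_zq-\nabla h_0 .
\]
Since $g$ is UI up to the boundary, the gradient of $\tilde w$ in $\R^d$ has no part on $\partial U$. Thus $\tilde w\in L^1(0,T;W^{1,1}_0(U))$. The equations for $w$ and $\tilde w$ give
\begin{align}
 \tfrac12\|w_T\|^2+\int_Q\tau(\nabla h)\cdot\nabla w&=0,\label{eq:2}\\
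 \langle w_T,\tilde w_T\rangle+\int_Q\big(\bar J\cdot\nabla w+\tau(\nabla h)\cdot\nabla\tilde w\big)&=0.\label{eq:3}
\end{align}

Let us justify \eqref{eq:3}. If $V$ is uniformly convex, the four vector fields in it are square integrable and the identity is standard. Otherwise $\nabla w$ and $\tau(\nabla h)$ are bounded, while $\bar J$ and $\nabla\tilde w$ are integrable. The equation for $w$ may then be tested with functions in $W^{1,1}_0(U)\cap L^2(U)$. The equation for $\tilde w$ may be tested with Lipschitz functions vanishing outside $U$, because these are limits of functions in $C^\infty_c(U)$ whose gradients converge boundedly a.e. Test each equation with a time mollification of the other solution, add, and remove the mollification.

Adding \eqref{eq:1} and \eqref{eq:2} and subtracting \eqref{eq:3}, we obtain
\[
 \tfrac12\limsup_N\E\|w^N_T-w_T\|^2+\int_Q\bE_z\big[(\tau(q)-\tau(\nabla h))\cdot(q-\nabla h)\big]\md z\le0 .
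\]
As $\tau$ is strictly monotone, $q=\nabla h(z)$ holds $\bP_z$-a.s.\ for a.e.\ $z$. So $\bP_z=\bP^{\nabla h(z)}$, and $w^N_T\to w_T$.

In case (b), $\E w^N$ does not depend on time and is bounded in $BV$. Along a subsequence it converges in $L^1$ to some $\tilde w\in W^{1,1}_0(U)$. We have $\nabla\cdot\bar J=0$ and $\nabla\cdot\tau(\nabla h_*)=0$. So \eqref{eq:1}--\eqref{eq:3} hold without their first terms, and we conclude as before. In particular $\nabla\tilde w=\nabla w$, so $\tilde w=w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Both $S^N_{s,t}$ and $S_{s,t}$ are contractions in $L^2$, so we may assume that $f\in C^\infty_c(U)$. Put $u_s=S^N_{s,t}f$ and $\bar u_s=S_{s,t}f$. The function $v_r=Nu_{r/N^2}$ vanishes outside $\La_N$ and solves $\partial_rv=-\nabla\cdot(\om\nabla v)$. Let $G=\nabla v$. For every realisation we have $|u|\le\|f\|_\infty$ and
\begin{equation}\label{eq:uenergy}
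 \|u_s\|^2+2N^{-d-2}\int_{N^2s}^{N^2t}\sum_{e\in E_N}\om_r(e)G_r(e)^2\,\md r=\|\Pi_Nf\|^2 .
\end{equation}
Thus Proposition~\ref{prop:ui}(iii) applies, with $t$ in place of $T$.

\textsc{Step 1.} Let $\mathcal A_N$ be events with $\PP(\mathcal A_N)\ge\delta>0$, along some subsequence. We claim that $\E[u_s\mid\mathcal A_N]\rightharpoonup\bar u_s$ in $L^2$ for every $s\le t$.

The field $\om G$ is UI on $(0,t)$, also under the conditioned measure. Along a further subsequence, therefore, $\E[u_s\mid\mathcal A_N]$ converges weakly for every $s$ to a weakly continuous limit $\hat u_s$, and the conditional mean of $\om G$ converges weakly in $L^1$ to some $\hat j$. These satisfy $\partial_s\hat u+\nabla\cdot\hat j=0$ and $\hat u_t=f$.

Take a local limit of $(g,G)$ on $(\ve,t-\ve)\times U$ under the conditioned measure. By Proposition~\ref{prop:loceq}, for a.e.\ $z$ the law of $g$ under $\bP_z$ is at most $\delta^{-1}$ times its law under $\bP^{\nabla h(z)}$. The former is stationary and the latter is ergodic, so they agree. Hence $G$ is a backward tangent field over $\bP^{\nabla h(z)}$. By \eqref{eq:weak} and \eqref{eq:tangent},
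\[
 \nabla\hat u=\bE_zG,\qquad\hat j=A(\nabla h)\nabla\hat u .
\]
Since $G$ is UI up to the boundary, $\hat u_s\in W^{1,1}_0(U)$ for a.e.\ $s$. By \eqref{eq:fatou}, \eqref{eq:tangent} and \eqref{eq:uenergy},
\[
 \int_\ve^{t-\ve}\!\!\int_U\nabla\hat u\cdot A(\nabla h)\nabla\hat u\le\tfrac12\|f\|^2 .
\]
Letting $\ve\to0$, we see that $\hat u\in L^2(0,t;H^1_0(U))$ solves $\partial_s\hat u+\cL_s\hat u=0$. Hence $\hat u=\bar u$, which proves the claim.

\textsc{Step 2.} For $\varphi\in L^2$ and $\delta>0$, apply the claim to the events $\{\pm\langle u_s-\bar u_s,\varphi\rangle>\delta\}$. Their probabilities must tend to zero. Thus
\begin{equation}\label{eq:weakprob}
 \langle u_s-\bar u_s,\varphi\rangle\to0\quad\text{in probability, for all }s\le t\text{ and }\varphi\in L^2.
\end{equation}
Let $\eta_\delta$ be a smooth mollifier at scale $\delta$. Then
\[
 \E\int_\ve^{t-\ve}\|u_s-u_s*\eta_\delta\|_{L^1}\,\md s\le C\delta\,[\,|G|\,]_{(\ve,t-\ve)},
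\]
and the last factor is bounded as $N\to\infty$. By \eqref{eq:weakprob}, $u*\eta_\delta\to\bar u*\eta_\delta$ pointwise in probability. Since $u$ is bounded, it follows that $\E\int_0^t\|u_s-\bar u_s\|^2\md s\to0$.

Finally, fix $s<t$. By \eqref{eq:uenergy}, $\|u_s\|$ is non-decreasing in $s$. Therefore
\[
 \limsup_N\E\|u_s\|^2\le\lim_{\delta\to0}\frac1\delta\int_s^{s+\delta}\|\bar u_{s'}\|^2\md s'=\|\bar u_s\|^2.
\]
Together with \eqref{eq:weakprob}, this gives $\E\|u_s-\bar u_s\|^2\to0$. The case $s=t$ is clear.
\end{proof}

\section{Central limit theorems}\label{sec:clt}
We first record how the interface responds to perturbations.

\begin{lemma}\label{lem:resp}
Let $F=N^{d/2}\langle h^N_t,f\rangle$ with $f\in L^2(U)$. Its derivative with respect to $\phi_0(x)$ is $N^{-d/2-1}S^N_{0,t}f(x)$. Its derivative with respect to $W$, in a direction $k\in L^2([0,t]\times\R^d)$, is $\sqrt2\int_0^t\langle S^N_{s,t}f,k_s\rangle\,\md s$.
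\end{lemma}

\begin{proof}
After subtracting the noise, \eqref{eq:sde} is an ordinary differential equation with a monotone $C^1$ vector field. Its solution is global and depends differentiably on $\phi_0$ and on the path of $B$. The variation $\dot h$ of $h^N$ vanishes outside $\La_N$ and solves
\[
 \partial_s\dot h=N^2\nabla\cdot(\om_{N^2s}\nabla\dot h)+\sqrt2\,N^{-d/2}\Pi_Nk_s .
\]
The operator on the right is symmetric, so $\partial_s\langle\dot h_s,S^N_{s,t}f\rangle=\sqrt2\,N^{-d/2}\langle k_s,S^N_{s,t}f\rangle$. Integrate over $[0,t]$.
\end{proof}

Both derivatives are bounded, because $\|S^N_{s,t}f\|\le\|f\|$. Recall the Gaussian Poincar\'e inequality: the variance of such a function of $W$ is at most the expected squared $L^2$-norm of its derivative.

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
The convergence of $h^N_t$ is Proposition~\ref{prop:loceq} with $T=t$. The left-hand side $R_N$ of \eqref{eq:main} is a centred function of the independent variables $\phi_0$ and $W$. We apply \eqref{eq:PI} in the first variable and the Gaussian Poincar\'e inequality in the second. By Lemma~\ref{lem:resp},
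\[
 \E R_N^2\le C\,\E\|S^N_{0,t}f-\Pi_NS_{0,t}f\|^2+2\int_0^t\E\|S^N_{s,t}f-S_{s,t}f\|^2\,\md s.
\]
This tends to zero by Theorem~\ref{thm:hom} and dominated convergence. The same bound shows that $\E R_N^2\le C\|f\|^2$. For deterministic $\phi_0$ we have $Y_0^N=0$. Apply both facts to $f(y)=e^{ik\cdot y}\one_U(y)$ and integrate against $(1+|k|^2)^{-\alpha}\md k$ to obtain the convergence in $H^{-\alpha}$.
\end{proof}

\begin{remark}\label{rem:tight}
Suppose that $V''$ is bounded, $\phi_0$ is deterministic and $f\in C_c^\infty(U)$. Testing the backward equation with $S^N_{s,t}f-\Pi_Nf$ gives $\|S^N_{t',t}f-\Pi_Nf\|^2\le C(t-t')$. By Lemma~\ref{lem:resp}, the derivative of $\langle Y^N_t-Y^N_{t'},f\rangle$ in $W$ then has squared norm at most $C(t-t')$. Gaussian concentration and Kolmogorov's criterion show that $\langle Y^N_\cdot,f\rangle$ is tight in $C([0,T])$, so it converges as a process.
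\end{remark}

For the Gibbs measure we must also show that the distant past contributes little, uniformly in $N$. This replaces a bound on the spectral gap.

\begin{lemma}\label{lem:tail}
In the stationary case,
\[
 \lim_{t\to\infty}\limsup_{N\to\infty}\sup_{\|f\|_\infty\le1}\int_t^\infty\E\|S^N_{0,s}f\|^2\,\md s=0 .
\]
\end{lemma}

\begin{proof}
By stationarity and \eqref{eq:uenergy}, the integrand is non-increasing in $s$. So it suffices to sum over integers $s=n$. Fix $n$, let $u_s=S^N_{s,n}f$, and define $G$ as in \eqref{eq:uenergy}. For $0\le k\le n$ put $y_k=\|u_{n-k}\|^2$, which is bounded and non-increasing in $k$. For $k<n$ let $I_k=(n-k-1,n-k)$ and
\[
 \rho_k=1+N^{-d-2}\int_{N^2I_k}\sum_{e\in E_N}\varrho_r(e)\,\md r .
\]
The $\rho_k$ all have the law of a variable $\rho=\rho^N$. By Proposition~\ref{prop:ui}(ii), $\lim_{K\to\infty}\limsup_N\E[\rho\one_{\rho>K}]=0$.

Let $m=(d+1)/d$. The discrete Sobolev inequality gives $\|u_s\|_{L^m}\le C\|G_{N^2s}\|_{L^1}$, and $\|u_s\|^2\le\|u_s\|_{L^m}^m$ since $|u|\le1$. By \eqref{eq:moder}, the Cauchy--Schwarz inequality and \eqref{eq:uenergy},
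\[
 y_{k+1}^{1/m}\le C\int_{I_k}\|G_{N^2s}\|_{L^1}\,\md s\le C\rho_k^{1/2}(y_k-y_{k+1})^{1/2}.
\]
Set $\beta=2-1/(d+1)\ge2/m$. As $y_k$ is bounded, we get $y_{k+1}^\beta\le C\rho_k(y_k-y_{k+1})$. Treating the cases $y_{k+1}\le y_k/2$ and $y_{k+1}>y_k/2$ separately, we deduce that
\[
 y_{k+1}^{1-\beta}-y_k^{1-\beta}\ge c/\rho_k .
\]

Let $M$ be the $\lceil n/2\rceil$-th smallest of $\rho_0,\dots,\rho_{n-1}$. Summing over $k$ gives $y_n\le C\min\{1,(M/n)^m\}$, because $1/(\beta-1)=m$. By Markov's inequality, $\PP(M>\lambda)\le2\,\PP(\rho>\lambda)$. Hence $\E y_n\le C\,\E\min\{1,(\rho/n)^m\}$. Since $m>1$,
\[
 \sum_{n\ge t}\E\|S^N_{0,n}f\|^2\le C\,\E\big[\rho\,\min\{1,(\rho/t)^{m-1}\}\big],
\]
and the claim follows from the uniform integrability of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
The convergence of the mean is in Proposition~\ref{prop:loceq}. Let $\|f\|_\infty\le1$. For every $t$, the variable $\langle Y^N_t,f\rangle$ has the law of $\langle Y^N_0,f\rangle$. Write
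\[
 \langle Y^N_t,f\rangle=\E\big[\langle Y^N_t,f\rangle\,\big|\,\phi_0\big]+\sqrt2\int_0^t\!\!\int_U\big(e^{(t-s)\cL}f\big)(y)\,W(\md s,\md y)+R_N .
\]
The Gaussian Poincar\'e inequality, applied conditionally on $\phi_0$, and Theorem~\ref{thm:hom} give $\E R_N^2\to0$ for fixed $t$.

Let $P_r$ be the semigroup of \eqref{eq:sde}. It is reversible and ergodic, so for $F\in L^2(\mu_N)$,
\[
 \Var_{\mu_N}(P_rF)=2\int_r^\infty\E\sum_x(\partial_xP_{r'}F(\phi_0))^2\,\md r'.
\]
By Lemma~\ref{lem:resp} and Jensen's inequality, this yields
\begin{equation}\label{eq:past}
 \Var\E\big[\langle Y^N_t,f\rangle\,\big|\,\phi_0\big]\le2\int_t^\infty\E\|S^N_{0,s}f\|^2\,\md s .
\end{equation}
The stochastic integral is Gaussian with variance $2\int_0^t\|e^{s\cL}f\|^2\md s$, which tends to $\langle f,(-\cL)^{-1}f\rangle$ as $t\to\infty$. Let $N\to\infty$ and then $t\to\infty$, using Lemma~\ref{lem:tail}. We obtain the convergence of the law and of the variance of $\langle Y^N_0,f\rangle$.

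Finally, \eqref{eq:past} with $t=0$ and Lemma~\ref{lem:tail} show that $\Var\langle Y^N_0,f\rangle\le C\|f\|_\infty^2$ for large $N$. Taking Fourier modes for $f$, we find that $\E\|\one_UY^N_0\|^2_{H^{-\alpha'}}$ is bounded for every $\alpha'>d/2$. The supports are bounded, so the fields are tight in $H^{-\alpha}$ for $\alpha>\alpha'$.
\end{proof}

\section{Uniform integrability estimates}\label{sec:ui}
In this section we prove Proposition~\ref{prop:ui}. We write $b=\nabla\cdot J$ in $\La_N$ for the drift, and $b=0$ elsewhere. Thus $b(x)=-\partial_xH_N$. The notation $[\,\cdot\,]_I$ and the term UI are used for fields on sites as well.

\subsection{The energy and the drift}
\begin{proof}[Proof of Proposition~\ref{prop:ui}(i)]
By \eqref{eq:growth} and the bound on $\nabla\ell_N$,
\begin{equation}\label{eq:coercive}
 J\nabla\psi\ge\tfrac12gJ-C .
\end{equation}
It\^o's formula gives
\[
 \md\,\tfrac12\sum_x\psi^2=\Big(|\La_N|-\sum_{e\in E_N}J\nabla\psi\Big)\md r+\sqrt2\sum_x\psi\,\md B,
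\]
and \eqref{eq:energy} follows by localisation and Fatou's lemma. In the stationary case we use instead
\[
 \E\sum_eJ\nabla\psi=\E\sum_x\psi(x)\,\partial_xH_N=|\La_N|,
\]
which is an integration by parts. By \eqref{eq:coercive}, $[gJ]_{(0,T)}$ is bounded. Then \eqref{eq:growth} shows that $g$, $J$ and $\om$ are UI.
\end{proof}

The field $J$ need not be bounded in $L^2$; for $V(s)=s^4$ the energy controls it only in $L^{4/3}$. Its divergence behaves better. To see this we use the regularising effect of gradient flows \cite[Theorems 4.3.2, 10.4.9 and 11.2.8]{AGS08}; see also \cite{ASZ09}.

Let $H$ be a convex $C^1$ function on $\R^n$ with $e^{-H}$ integrable. For a probability measure $\nu$ with density $\pi\in W^{1,1}_{\rm loc}$, put $\mathbf s=\partial\pi/\pi+\partial H$ and $\mathcal I(\nu)=\int|\mathbf s|^2\md\nu$. For other measures put $\mathcal I(\nu)=\infty$. Let $\nu_r$ be the law at time $r$ of the solution of $\md\psi=-\partial H\,\md r+\sqrt2\,\md B$. If $\nu_0$ and $\nu$ have finite second moments, then
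\begin{equation}\label{eq:AGS}
 \mathcal I(\nu_r)\le\mathcal I(\nu)+r^{-2}\,\mathcal W_2(\nu_0,\nu)^2,
\end{equation}
where $\mathcal W_2$ is the Wasserstein distance.

\begin{lemma}\label{lem:drift}
The field $b^2$ is UI on $(\ve,T)$, and on $(0,T)$ in the stationary case.
\end{lemma}

\begin{proof}
Let $\mathbf s$ be associated with the law $\nu_r$ of $\psi_r$. In the stationary case $\mathbf s=0$. Otherwise take for $\nu$ the measure with density proportional to $\exp(-H_N-|\psi|^2/(2N^2))$. Integration by parts gives
\[
 \int\Big(N^{-2}|\psi|^2+\sum_eJ\nabla\psi\Big)\md\nu=|\La_N|,
\]
so $\int|\psi|^2\md\nu\le CN^{d+2}$ by \eqref{eq:coercive}. Hence $\mathcal I(\nu)\le CN^{d-2}$ and $\mathcal W_2(\nu_0,\nu)^2\le CN^{d+2}$. By \eqref{eq:AGS},
\begin{equation}\label{eq:score}
 \E\sum_x\mathbf s_x^2\le C(1+\ve^{-2})N^{d-2}\qquad\text{for }r\ge\ve N^2 .
\end{equation}

Let $F(b)=\operatorname{sign}(b)\min\{(|b|-K)_+,L\}$. We have $\partial_xb(x)=-\om(x)$, where $\om(x)=\sum_{e\ni x}\om(e)$. For a.e.\ $r$ the drift is integrable, so the density of $\nu_r$ lies in $W^{1,1}$. Integrating by parts in $\psi(x)$, we obtain, with $b=b(x)$,
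\[
 \E F(b)^2\le\E[bF(b)]\le\E\big[\om(x)\one_{|b|\ge K}\big]+\E|F(b)\,\mathbf s_x| .
\]
Apply Young's inequality and let $L\to\infty$. This gives
\[
 \E(|b|-K)_+^2\le2\,\E\big[\om(x)\one_{|b|\ge K}\big]+\E\,\mathbf s_x^2 .
\]
Now average over space and time. The last term contributes $O(N^{-2})$ by \eqref{eq:score}. The first is small for large $K$, since $\om$ is UI and $[\,|b|\,]_{(0,T)}$ is bounded. As $b^2\one_{|b|>2K}\le4(|b|-K)_+^2$, the lemma follows.
\end{proof}

\subsection{Resistances and gradients}
\begin{proof}[Proof of Proposition~\ref{prop:ui}(ii)]
The second term in $\varrho$ is a local average of $\om$, so it is UI. For the first, fix $e\in E_N$ and $I=[n,n+1]$. Put $X_r=g_r(e)$ and $a=\int_IV''(X_r)\,\md r$. Then $\md X=\nabla b(e)\,\md r+\varsigma\,\md\tilde B$ for a Brownian motion $\tilde B$, where $\varsigma^2\in\{2,4\}$.

Choose $R$ with $Z\subset(-R,R)$. Choose $\Gamma\in C_c^\infty((-R,R))$ which equals $\frac12(s-s_0)^2$ near each $s_0\in Z$. By Assumption~\ref{ass:V}(ii),
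\[
 |\Gamma|+(\Gamma')^2\le CV'',\qquad\one_{[-R,R]}\le\Gamma''+CV''.
\]
Let $\zeta(r)=(r-n)(n+1-r)$. It\^o's formula for $\zeta\,\Gamma(X)$, which vanishes at both ends of $I$, and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:ito}
 \int_I\zeta\,\one_{|X|\le R}\,\md r\le Ca+Ca^{1/2}\Big(\int_I(\nabla b(e))^2\md r\Big)^{1/2}+|M| .
\end{equation}
Here $M$ is the terminal value of a continuous martingale with quadratic variation at most $Ca$.

If $X$ spends at least half of $I$ in $[-R,R]$, then the left-hand side of \eqref{eq:ito} is at least a constant $3c_0>0$. One of the three terms on the right is then at least $c_0$. Otherwise, the Cauchy--Schwarz inequality gives $\frac14\le a\int_I\one_{|X|>R}/V''(X)\,\md r$. In all cases,
\[
 \frac1a\le C+C\int_I\Big((\nabla b(e))^2+\frac{\one_{|X|>R}}{V''(X)}\Big)\md r+\frac1a\,\one_{|M|\ge c_0}.
\]
The first integrand is UI by Lemma~\ref{lem:drift}. The second is UI by Assumption~\ref{ass:V}(i) and the bound on $[gJ]$. By the exponential martingale inequality, the last term exceeds $\lambda$ with probability at most
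\[
 \PP\big(|M|\ge c_0,\ \langle M\rangle\le C/\lambda\big)\le2e^{-c\lambda}.
\]
So it is UI as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ui}(iii)]
For $r,r'\in I=[n,n+1]$, the equation for $v$ gives
\[
 |G_r(e)|\le|G_{r'}(e)|+2\sum_{e'\sim e}\int_I\om(e')|G(e')| .
\]
Average over $r'$ with a weight proportional to $\om_{r'}(e)$ and apply the Cauchy--Schwarz inequality to each term. This yields \eqref{eq:moder}. Consequently, for every measurable set $\mathcal B$ of outcomes, times and edges, and for large $N$,
\begin{align*}
 [\,|G|\one_{\mathcal B}]_{(\ve,T-\ve)}^2&\le C\,[\varrho\one_{\mathcal B}]_{(\ve,T-\ve)}\,[\om G^2]_{(0,T)},\\
 [\,\om|G|\one_{\mathcal B}]_{(0,T)}^2&\le[\om\one_{\mathcal B}]_{(0,T)}\,[\om G^2]_{(0,T)} .
\end{align*}
Since $\varrho$ and $\om$ are UI on the respective intervals, so are $G$ and $\om G$.
\end{proof}

\end{document}
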